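\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\toq}{\to_{\mathrm{q}}}
\newcommand{\toqc}{\to_{\mathrm{qc}}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\supp}{supp}

\title{Quantum homomorphisms to smooth digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the quantum homomorphism problems of all finite digraphs without sources and sinks.
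If such a digraph $H$ is homomorphically equivalent to a disjoint union of directed cycles, then the existence of a finite-dimensional quantum homomorphism to $H$ can be tested in polynomial time.
In every other case it is undecidable.
This is the quantum counterpart of the theorem of Barto, Kozik and Niven that settled the conjecture of Bang-Jensen and Hell.
\end{abstract}

\maketitle

\section{Introduction}

Hell and Ne\v{s}et\v{r}il~\cite{HN} showed that the homomorphism problem to a loopless undirected graph is NP-complete unless the graph is bipartite.
Bang-Jensen and Hell~\cite{BJH} conjectured an extension to \emph{smooth} digraphs, those in which every vertex has an incoming and an outgoing arc.
Almost twenty years later, Barto, Kozik and Niven~\cite{BKN} proved their conjecture: the problem is NP-complete unless the target is homomorphically equivalent to a disjoint union of directed cycles.
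Here we determine what becomes of this dichotomy for \emph{quantum} homomorphisms.

Quantum homomorphisms were introduced for graphs by Man\v{c}inska and Roberson~\cite{MR}.
We use the version of Abramsky, Barbosa, de Silva and Zapata~\cite{ABSZ}, often called oracular, which describes the perfect finite-dimensional strategies of the constraint--variable game.
Bipartite targets are tractable~\cite{MR}, and entanglement gives no advantage for targets of bounded width~\cite{BZ}.
Undecidability originates in the work of Slofstra~\cite{Slo19,Slo20} on linear systems modulo $2$.
It has been carried to other targets by means of commutativity gadgets~\cite{Ji,CM} and quantum polymorphisms~\cite{CJM}.
The closest results to ours concern particular families.
Ciardo, Joubert and Mottet~\cite{CJM} treated odd cycles and the three-vertex Siggers digraph.
Complete graphs were treated in~\cite{Culf,KN}, and graphs coming from association schemes in~\cite{CHJKM}.

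We settle the problem for all smooth digraphs, and so in particular for all undirected graphs.
Write $X\toq H$ if there is a finite-dimensional quantum homomorphism, and $X\toqc H$ if there is one in the commuting operator model.

\begin{theorem}\label{thm:main}
Let $H$ be a finite smooth digraph.
\begin{enumerate}[label=(\roman*)]
\item If $H$ is homomorphically equivalent to a disjoint union of directed cycles, then $X\to H$, $X\toq H$ and $X\toqc H$ are equivalent, and can be tested in polynomial time.
\item Otherwise it is undecidable whether $X\toq H$. In fact, no algorithm that halts on all inputs accepts every $X$ with $X\toq H$ and rejects every $X$ with $X\not\toqc H$.
\end{enumerate}
\end{theorem}

The idea is to show that a target with a decidable problem can be replaced by a classical target of bounded width, to which the theorem of~\cite{BKN} applies.
Sections~\ref{sec:linear} and~\ref{sec:diagrams} give two conditions on quantum polymorphisms that force undecidability.
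Section~\ref{sec:decay} shows that, if neither holds, quantum polymorphisms destroy every imperfect correlation.
Section~\ref{sec:sections} uses this to round fractional solutions to quantum ones, and Section~\ref{sec:main} builds the classical target.
The use of polymorphisms to reduce correlation goes back to Kun and Szegedy~\cite{KS} and to Brown-Cohen and Raghavendra~\cite{BCR}, and rests on the tensorisation of maximal correlation~\cite{Wit}.
Rounding one minimal quotient at a time follows the pattern of Barto and Kozik~\cite{BK}.

\section{Preliminaries}

All structures are finite and have a finite relational signature.
An \emph{algebra} is a von Neumann algebra $M$ with a faithful normal tracial state $\tau$.
We regard $L^2(M)$ as a real Hilbert space.
Tensor products, weighted direct sums, nonzero corners and tracial ultraproducts of algebras are algebras.

A \emph{POVM} on a finite set $B$ is a family $(E(a))_{a\in B}$ of positive elements with sum $1$.
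It is a \emph{PVM} if these are projections.
For $\varphi\in\R^B$ we put $E(\varphi)=\sum_a\varphi(a)E(a)$, and $r_*E$ denotes the image of $E$ under a map $r$.
For an equivalence relation $\theta$ on $B$, let $\F_\theta\subseteq\R^B$ be the space of functions that are constant on its classes.
Equivalence relations are ordered by inclusion.

\begin{definition}
A \emph{quantum homomorphism} from $X$ to $A$ over an algebra $M$ assigns to each $x\in X$ a PVM $P_x$ on $A$ with the following property.
For every tuple $(x_1,\dots,x_r)\in R^X$, the PVMs $P_{x_i}$ commute, and $\prod_iP_{x_i}(a_i)=0$ unless $(a_1,\dots,a_r)\in R^A$.
We write $X\toqc A$ if one exists, and $X\toq A$ if one exists with $M$ finite-dimensional.
\end{definition}

Tensor products show that both relations are transitive, and that they hold for a disjoint union as soon as they hold for its parts.

\begin{definition}
A structure $A$ is \emph{tame} if some algorithm that halts on all inputs accepts every $X$ with $X\toq A$ and rejects every $X$ with $X\not\toqc A$.
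\end{definition}

Following~\cite{CJM}, a \emph{quantum polymorphism} of $A$ is a quantum homomorphism $f$ from $A^n$ to $A$.
We write $f(u)$ for its PVM at $u\in A^n$, with entries $f(u)_a$.
For $\sigma\colon[n]\to[m]$, the \emph{minor} $f_\sigma$ is given by $f_\sigma(u)=f(u\circ\sigma)$.
The unary minor is the \emph{diagonal} of $f$.
For a prime $p$, let $\Aff_p(n)=\{c\in\Z_p^n:\sum_ic_i=1\}$, with minors $(c_\sigma)_j=\sum_{\sigma(i)=j}c_i$.
We identify $[n]$ with the set of unit vectors in $\Aff_p(n)$.

We need the following known results.
A clone on a set $C$ is \emph{abelian} if its operations satisfy $h(u,w)=h(v,w)\Rightarrow h(u,w')=h(v,w')$ for all tuples $u,v,w,w'$.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item \textup{\cite{BKN}} A smooth digraph with a weak near-unanimity polymorphism retracts onto a disjoint union of directed cycles.
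\item \textup{\cite{BK,BOP}, see also~\cite{BKW}.} A structure has bounded width if and only if, for every prime $p$, there is no minor-preserving map from its classical polymorphisms to $\Aff_p$. In that case its core has a weak near-unanimity polymorphism.
\item \textup{\cite{Tay,HM,BKS}} Let $\mathcal C$ be an idempotent abelian clone on a finite set. Either $\mathcal C$ has a minor-preserving map to the projections, or the set carries an abelian group structure for which all operations of $\mathcal C$ are affine.
\item \textup{\cite{KMS}} For every computable function $T$, some finitely presented residually finite group has a word problem that cannot be solved in time $T$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:abelian}
In (c), if the set $C$ has at least two elements, then $\mathcal C$ has a minor-preserving map to some $\Aff_p$.
In the affine case the operations are $\sum_ir_ix_i$ with $r_i\in\operatorname{End}(C)$ and $\sum_i r_i=1$.
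Take a prime $p$ dividing $|C|$, and apply to the $r_i$ an additive map $\operatorname{End}(C)\to\Z_p$ that sends $1$ to $1$.
\end{remark}

\section{Linear systems}\label{sec:linear}

Fix a prime $p$, and let $\zeta=e^{2\pi i/p}$.
An \emph{operator solution} of a linear system over $\Z_p$ assigns to the variables unitaries $s_x$ in an algebra, with $s_x^p=1$.
For every equation $\sum c_xx=b$, the unitaries involved must commute and satisfy $\prod s_x^{c_x}=\zeta^b$.

For odd $p$, inconsistent systems with operator solutions were found in~\cite{SZ}, and with finite-dimensional ones in~\cite{Cia,DDZ,Fre}.
We need an undecidability statement for all $p$.
The construction below is modelled on Leary's branched Bestvina--Brady groups~\cite{Lea}.

\begin{lemma}\label{lem:linear}
No algorithm that halts on all inputs accepts every system over $\Z_p$ with a finite-dimensional operator solution and rejects every system with no operator solution.
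\end{lemma}
\begin{proof}
Given a finitely presented group $\Pi$ and a word $w$, let
\[G=\langle \Pi,a,b,J\mid J\text{ central},\ J^p=1,\ [[w,a],b]=J\rangle .\]
If $w=1$ in $\Pi$, then $J=1$ in $G$.

Suppose that $w\neq1$ in a finite quotient $\Pi_0$ of $\Pi$.
Then $c=[w,a]$ is a nontrivial element of the kernel of $\Pi_0*\langle a\rangle\to\Pi_0$, which is a free group.
Free groups are residually $p$, so $\Pi_0*\langle a\rangle$ has a finite quotient $\Pi_1$ in which $p$ divides the order of $c$.
The subgroup $\langle c,J\rangle$ of $\Pi_1\times\langle J\rangle$ has an automorphism that fixes $J$ and sends $c^{-1}$ to $c^{-1}J$.
In the regular representation of $\Pi_1\times\langle J\rangle$, this is conjugation by some permutation $b$.
So $J\ne1$ in a finite quotient $G_0$ of $G$.

Let $L$ be a flag triangulation of the presentation complex of $\langle\Pi,a,b\mid[[w,a],b]\rangle$.
Let $\epsilon$ be an alternating function on oriented triangles that is $1$ on one positively oriented triangle of the last $2$-cell, and $0$ on all other triangles.
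By van Kampen's theorem, $G$ has a unitary representation with $J\mapsto\zeta^k$ on a given space if and only if there are unitaries $g_{uv}=g_{vu}^{-1}$ on that space, one for each oriented edge, with
\begin{equation}\label{eq:holonomy}
g_{uv}g_{vv'}g_{v'u}=\zeta^{k\epsilon(uvv')}\quad\text{for all triangles }uvv'.
\end{equation}
Let $\mathcal S$ be the system with variables $x_{uv}=-x_{vu}$ and equations $x_{uv}+x_{vv'}+x_{v'u}=\epsilon(uvv')$.
If $w=1$, then $\mathcal S$ has no operator solution.

Now suppose that $G_0$ exists.
For $k\in\Z_p\setminus\{0\}$, let $\Hs_k$ carry the representation of $G_0$ induced from $J\mapsto\zeta^k$, and let $\Hs_0$ be a trivial representation of the same dimension.
On $\Hs=\bigoplus_k\Hs_k$ we obtain operators $g_{uv}$ of degree $0$ that satisfy \eqref{eq:holonomy} on $\Hs_k$ and equal $1$ on $\Hs_0$.
All matrices in this construction are monomial with $p$th roots of unity as nonzero entries, so they generate finite groups.

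We claim that, after tensoring $\Hs$ with a further space, there are unitaries $t_v$ of degree $1$ such that $t_v^p=1$, and $t_u$ commutes with $g_{uv}t_vg_{vu}$ for every edge $uv$.
We add the vertices one at a time.
Let $v$ be the new vertex, and put $h_u=g_{vu}t_ug_{uv}$ for each earlier neighbour $u$.
Suppose that two such neighbours $u,u'$ are adjacent.
Then $vuu'$ is a triangle, and by \eqref{eq:holonomy} the operator $h_{u'}$ is a scalar multiple of $g_{vu}(g_{uu'}t_{u'}g_{u'u})g_{uv}$.
So $h_u$ and $h_{u'}$ commute.

Let $\lambda$ be the regular representation of the finite group $K$ generated by the $h_u$.
Pass to $\Hs\otimes\ell^2(K)$, replacing $t_u$ by $t_u\otimes\lambda(h_u)$ for the neighbours of $v$, and tensoring all other operators with $1$.
The earlier relations persist.
Choose a permutation matrix $S$ on $\Hs$ of degree $1$ with $S^p=1$, and define
\[t_v(\xi\otimes\delta_h)=hSh^{-1}\xi\otimes\delta_h .\]
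This commutes with every $h_u\otimes\lambda(h_u)$, which proves the claim.

Let $s_{uv}$ be the restriction of $t_u^{-1}g_{uv}t_vg_{vu}$ to degree $0$, where it equals $t_u^{-1}g_{uv}t_v$.
Then $s_{uv}^p=1$ and $s_{vu}=s_{uv}^{-1}$, and $s_{uv}s_{vv'}s_{v'u}=\zeta^{\epsilon(uvv')}$ on every triangle.
As above, $t_u$, $g_{uv}t_vg_{vu}$ and $g_{uv'}t_{v'}g_{v'u}$ commute, so the three unitaries of a triangle commute.
Thus $\mathcal S$ has a finite-dimensional operator solution.

An algorithm as in the statement would therefore solve the word problem of every finitely presented residually finite group, within one computable time bound for long words.
This contradicts Theorem~\ref{thm:known}(d).
\end{proof}

We recall the long code reduction, as in~\cite{CJM}.
Let $\mathcal S$ be a system in which each equation on its own is solvable.
For a variable $x$ put $L_x=\Z_p$, and for an equation $e$ let $L_e$ be its set of solutions.
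We have projections $\pi\colon L_e\to L_x$ for $x$ in $e$.
Operator solutions correspond to PVMs on these sets that are compatible with the projections.

Let $X_{\mathcal S}(A)$ be the disjoint union of the powers $A^{L_x}$ and $A^{L_e}$, with $u\in A^{L_x}$ identified with $u\circ\pi\in A^{L_e}$.
A finite-dimensional operator solution gives $X_{\mathcal S}(A)\toq A$: to $u\colon L_e\to A$ assign the image under $u$ of the PVM on $L_e$, and likewise for $L_x$.
Conversely, a quantum homomorphism $X_{\mathcal S}(A)\to A$ consists of quantum polymorphisms $f_x,f_e$ with $f_x=(f_e)_\pi$.
Finally, the sets $L_x$ and $L_e$ are affine spaces, and the maps
\begin{equation}\label{eq:bary}
\Aff_p(L)\to L,\qquad c\mapsto\textstyle\sum_\ell c_\ell\,\ell
\end{equation}
commute with the projections.

\section{Diagrams and two sources of undecidability}\label{sec:diagrams}

\begin{definition}
A \emph{diagram} $\B$ consists of finitely many finite sets $B_x$, indexed by \emph{nodes}, and finitely many maps $\pi\colon B_z\to B_y$, called \emph{arrows}.
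A \emph{POVM solution} is a family of POVMs $E_x$ on $B_x$ in one algebra, with $\pi_*E_z=E_y$ for all arrows.
It is a \emph{section} if all $E_x$ are PVMs, and a \emph{distribution} if the algebra is $\mathbb C$.

A \emph{polymorphism} of arity $n$ is a family of PVMs $f(u)$ on $B_x$ in one algebra, for all nodes $x$ and all $u\in B_x^n$, with $\pi_*f(u)=f(\pi u)$ for all arrows.
A unary polymorphism is an \emph{endomorphism}.
\end{definition}

We write $\varphi^f(u)=f(u)(\varphi)$, and view $\varphi^f$ as an element of $(\R^{B_x})^{\otimes n}\otimes M$.
Polymorphisms have minors and weighted direct sums.
They can also be composed:
\[g(f_1,\dots,f_m)(u^1,\dots,u^m)_b=\sum_{a}f_1(u^1)_{a_1}\otimes\dots\otimes f_m(u^m)_{a_m}\otimes g(a)_b .\]
We abbreviate $g(f,\dots,f)$ to $g\circ f$.

A subdiagram is \emph{closed} if every polymorphism restricts to it.
An equivalence relation $\theta$ on $B_x$ is a \emph{congruence} if $\varphi^f\in\F_\theta^{\otimes n}\otimes M$ for all $f$ and all $\varphi\in\F_\theta$.
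Kernels of arrows are congruences, and so are meets and joins of congruences.
Polymorphisms act on each \emph{quotient} $Z=B_x/\theta$.
A relation $R$ on $Z$ is \emph{invariant} if $f(u)_bf(v)_{b'}=0$ whenever all $(u_i,v_i)$ lie in $R$ and $(b,b')\notin R$.
For an endomorphism $s$, let
\[sR=\{(b,b'):s(a)_b\,s(a')_{b'}\neq0\text{ for some }(a,a')\in R\}.\]

\begin{definition}
A diagram is \emph{hard} if there is a prime $p$ with the following property.
For every endomorphism $s$ over an algebra $M$, there are an algebra $M'$ and a map $\xi$ that assigns to each $n$-ary polymorphism $f$ over $M$ with diagonal $s$ a PVM $\xi(f)$ on $\Aff_p(n)$ in $M'$, in such a way that $\xi$ commutes with taking minors.
\end{definition}

A diagram with a hard closed subdiagram is hard.

An instance $X$ of $A$ has a diagram $\D(X)$, with a copy of $A$ for each element, a copy of $R^A$ for each constraint in $R^X$, and the coordinate projections as arrows.
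We allow a constraint to be listed more than once.
The sections of $\D(X)$ are the quantum homomorphisms from $X$ to $A$.
Every quantum polymorphism of $A$ induces a polymorphism of $\D(X)$.
A subdiagram is \emph{$A$-closed} if all of these restrict to it.

\begin{lemma}\label{lem:hard}
If $A$ is tame, then no $A$-closed subdiagram of any $\D(X)$ is hard.
\end{lemma}
\begin{proof}
Suppose that one is hard, with prime $p$, and let $\mathcal S$ be a system over $\Z_p$ with $X_{\mathcal S}(A)\toqc A$.
On a connected component of $\mathcal S$, all the polymorphisms $f_x,f_e$ have the same diagonal.
Restricting them and applying $\xi$ and \eqref{eq:bary} gives an operator solution of that component.
So $\mathcal S$ has an operator solution.
Hence the algorithm for $A$, run on $X_{\mathcal S}(A)$, contradicts Lemma~\ref{lem:linear}.
\end{proof}

A list of pairs $(a_i,a_i')$, $i\in[n]$, spans a \emph{cube}: for $\varepsilon\in\{0,1\}^n$, the tuple $u_\varepsilon$ has $i$th entry $a_i$ if $\varepsilon_i=0$, and $a_i'$ otherwise.

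\begin{lemma}\label{lem:additive}
Let $N$ be a congruence on a quotient $Z$, and let $\Phi\subseteq\R^Z$. Suppose the following.
\begin{enumerate}[label=(\roman*)]
\item For all $f$, all $\varphi\in\Phi$ and every cube spanned by pairs in $N$, we have $\varphi^f(u_\varepsilon)=W_0+\sum_i\varepsilon_iW_i$, where the increments $W_1,\dots,W_n$ commute.
\item For every endomorphism $s$, some $\varphi^s$ with $\varphi\in\Phi$ is not constant on some $N$-class.
\end{enumerate}
Then the diagram is hard.
\end{lemma}
\begin{proof}
For $R\subseteq N$, let $k(R)$ be the largest $r$ such that a product of $r$ increments with distinct indices is nonzero, for some $f$, some $\varphi\in\Phi$ and some cube spanned by pairs in $R$.
The mixed difference of $(\varphi^r)^f$ in $r$ coordinates is $r!$ times the product of the corresponding increments, and that of any lower power is zero.
Since $\varphi$ is a root of a polynomial of degree $|Z|$, it follows that $k(R)<|Z|$.

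Let $s$ be an endomorphism.
For a pair $(a_j,a_j')\in R$, put $w_j(b,b')=s(a_j)_b\,s(a_j')_{b'}$.
The nonzero $w_j(b,b')$ are pairwise orthogonal in $L^2(M)$.
For every function $\chi$ and every polymorphism $g$,
\[\chi^{g\circ s}(u_\varepsilon)=\sum_{b,b'}\Big(\bigotimes_jw_j(b_j,b_j')\Big)\otimes\chi^g(b_\varepsilon),\]
where $b_\varepsilon$ is the cube spanned by the pairs $(b_j,b_j')$.
Take $\chi=\varphi^r$ and form mixed differences.
We see that a nonzero product of increments of $g$ over pairs in $sR$ gives one of $g\circ s$ over pairs in $R$.

Choose $s_0$ with $k=k(s_0N)$ minimal, and let $R=s_0N$.
By (ii), $k\geq1$.
For any $s$ we have $sR=(s\circ s_0)N$, so $k(sR)\geq k$.
Hence there are $g$, $\varphi$ and pairs $p_1,\dots,p_m\in R$ for which the increments of $g\circ s$ satisfy $W_1\cdots W_k\neq0$.

Let $f$ be $n$-ary with diagonal $s$.
Consider $g(f,s,\dots,s)$ on the cube spanned by $n$ copies of $p_1$ followed by $p_2,\dots,p_m$.
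Its increments are $Y_1,\dots,Y_n,W_2,\dots,W_m$, where $\sum_iY_i=W_1$.
Put $X_i=Y_iW_2\cdots W_k$.
These elements are self-adjoint, and $X_iX_j=0$ for $i\neq j$ because $k(R)=k$.
Their sum $W_1\cdots W_k$ is nonzero and does not depend on $f$, and they add up under minors.
So their support projections form the required PVM $\xi(f)$ on $[n]$, in the corner given by the support of $W_1\cdots W_k$.
\end{proof}

For the second criterion, put $\Delta_f(u,v)=\sum_bf(u)_bf(v)_b$.
A \emph{clique} of a relation $R$ is a set $C$ with $C\times C\subseteq R$.

\begin{lemma}\label{lem:abelian}
Let $R$ be a reflexive, symmetric, invariant relation on a quotient $Z$. Suppose the following.
\begin{enumerate}[label=(\roman*)]
\item $f(u)$ and $f(v)$ commute whenever all $(u_i,v_i)$ lie in $R$.
\item $\Delta_f((u,w),(v,w))=\Delta_f((u,w'),(v,w'))$ whenever all entries lie in one clique.
\item No endomorphism $s$ has $s(a)=s(a')$ for all $(a,a')\in R$.
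\end{enumerate}
Then the diagram is hard.
\end{lemma}
\begin{proof}
For a clique $C$, the PVMs $f(u)$ with $u\in C^n$ have a joint PVM on the set of maps $h\colon C^n\to Z$.
Say that $h$ \emph{occurs} if its projection is nonzero for some $f$.
The image of such a map is a clique.
Occurring maps are closed under minors, and under composition whenever the composite is defined.
By (ii), they satisfy the implication that defines abelian clones.

Call a pair $(a,a')\in R$ \emph{rigid} if $\tau(\Delta_s(a,a'))=0$ for all endomorphisms $s$.
Call a clique rigid if all its pairs of distinct elements are rigid.
Occurring unary maps send rigid cliques injectively to rigid cliques.

By an ultraproduct argument, some endomorphism $e$ maximises $\sum_{(a,a')\in R}\tau(\Delta_e(a,a'))$.
Every pair of distinct elements in $eR$ is rigid, since otherwise some $s\circ e$ would give a larger sum.
By (iii) there is such a pair.
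Moreover, every map that occurs for a polymorphism of the form $e\circ f$ has a rigid image.

Among the rigid cliques of maximum size, choose $C$ so that each image of $C$ under an occurring unary map can be mapped back onto $C$ by another one.
This is possible because there are finitely many cliques.
The idempotent occurring maps $C^n\to C$ form an abelian clone $\mathcal C$, and $|C|\geq2$.
Let $\eta\colon\mathcal C\to\Aff_p$ be given by Remark~\ref{rem:abelian}.

Given $s$, fix a map $h_0\colon C\to Z$ whose projection $P$ for $e\circ s$ is nonzero.
Fix also an occurring map $r\colon h_0(C)\to C$ with $rh_0=\mathrm{id}$; it exists because permutations of $C$ have finite order.
Let $f$ have diagonal $s$.
Then $P$ is the sum of the projections, for $e\circ f$, of the maps $h\colon C^n\to Z$ with diagonal $h_0$.
If such a projection is nonzero, then the image of $h$ is a rigid clique containing $h_0(C)$, so it equals $h_0(C)$, and $rh\in\mathcal C$.
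Let $\xi(f)$ be the image of this PVM, in the corner given by $P$, under $h\mapsto\eta(rh)$.
\end{proof}

\section{Decay of correlations}\label{sec:decay}

Polymorphisms act on distributions by $(f\mu)_x(a)=\sum_u\mu_x^{\otimes n}(u)\,\tau(f(u)_a)$.
We have $g(f\mu)=(g\circ f)\mu$, and direct sums give convex combinations.
So the closure of an orbit is convex and invariant.
Some $f\mu$ has a support that contains all the others, and this support is a closed subdiagram.
We say that $\mu$ \emph{generates} it.
Norms of functions $\varphi^f$ are taken in $L^2(\mu_x^{\otimes n})\otimes L^2(M)$.

\begin{definition}
Let $\sim$ be the equivalence relation on pairs $(x,\varphi)$, with $\varphi\in\R^{B_x}$, generated by $(y,\psi)\sim(z,\psi\circ\pi)$ for all arrows.
The diagram is \emph{flat} if $(x,\varphi)\sim(x,\varphi')$ implies $\varphi=\varphi'$.
A distribution is flat if its support is a flat diagram.
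\end{definition}

\begin{lemma}\label{lem:flat}
If $\mu$ is flat, then so is every distribution $\nu$ in the closure of its orbit.
\end{lemma}
\begin{proof}
Consider a closed walk $x_0,\dots,x_k=x_0$ along arrows, in either direction.
Each step gives a contraction $T_i\colon L^2(\mu_{x_i})\to L^2(\mu_{x_{i-1}})$, which is a pullback or a conditional expectation.
Let $T=T_1\cdots T_k$.
If $\|T\varphi\|=\|\varphi\|$, then $(x_0,\varphi)\sim(x_0,T\varphi)$ on the support of $\mu$, so $T\varphi=\varphi$.
Thus $T$ is the direct sum of an identity and an operator of norm at most some $\rho<1$.
The same holds for $T^{\otimes n}$, so for all vector-valued $F$,
\[(1-\rho^2)\,\|F-T^{\otimes n}F\|^2\leq4\big(\|F\|^2-\|T^{\otimes n}F\|^2\big).\]

Let $\nu=\lim f_j\mu$, and let $\varphi_0,\dots,\varphi_k$ be functions that match along the walk on the support of $\nu$.
Put $F_i=\varphi_i^{f_j}$.
As $j\to\infty$, both $\|F_{i-1}-T_i^{\otimes n}F_i\|$ and $\|F_{i-1}\|-\|F_i\|$ tend to $0$.
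The inequality then gives $\|F_0-F_k\|\to0$, so $\varphi_0=\varphi_k$ on the support of $\nu$.
\end{proof}

\begin{definition}
A diagram is \emph{reduced} if it is not hard, it has a flat distribution, and every flat distribution generates the whole diagram.
\end{definition}

\emph{For the rest of this section $\B$ is reduced.}
In particular, $\B$ is flat and its arrows are surjective.

Let $Q$ be a quotient, with quotient map $q_x\colon B_x\to Q$.
Transporting $q_x$ along $\sim$, we reach a set of nodes, the \emph{domain} of $Q$.
By flatness, each node $z$ of the domain receives a unique surjection $q_z\colon B_z\to Q$.
Its kernel is a congruence, and polymorphisms act on $Q$ in the same way through every $q_z$.
If $\pi\colon B_z\to B_y$ is an arrow and $y$ is in the domain, then so is $z$, and $q_z=q_y\pi$.
If $z$ is in the domain and $y$ is not, we call $\pi$ a \emph{boundary arrow}.
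In that case $\ker\pi\not\leq\ker q_z$.

A \emph{coupling} of $\mu$ on a quotient $Z$ is a probability distribution on $Z\times Z$ whose marginals are both given by $\mu$.
We view couplings as bilinear forms on $\R^Z$, and write $\mu$ for the diagonal coupling.
Polymorphisms act on them by
\[(f\Lambda)(\varphi,\psi)=\sum_{u,v}\Lambda^{\otimes n}(u,v)\,\tau\big(\varphi^f(u)\psi^f(v)\big).\]
For an equivalence relation $\theta$, let $\Pi_\theta$ be the orthogonal projection of $L^2(\mu)$ onto $\F_\theta$, and let $\Lambda_\theta$ be the coupling $\langle\varphi,\Pi_\theta\psi\rangle$.
The \emph{$k$th level} of $L^2(\mu)^{\otimes n}$ relative to $\theta$ is the sum of the tensor products with $k$ factors $\F_\theta^\perp$ and $n-k$ factors $\F_\theta$.

\begin{definition}
Fix congruences $\alpha,\beta$ on $Z$.
A \emph{datum} $\omega=(\mu,\Lambda,\Gamma)$ consists of a flat distribution and two couplings of it on $Z$, with $\Lambda$ symmetric and positive semidefinite.
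Put $D=\mu-\Lambda$ and $D'=\Gamma-\Lambda$.
The datum is \emph{$\rho$-bounded} if the form
\[b_\rho(\varphi,\psi)=\rho D(\varphi,\varphi)+\rho D(\psi,\psi)-2D'(\varphi,\psi)\]
is nonnegative on $\F_\alpha\times\F_\beta$.
It \emph{decays} if the closure of its orbit contains a $0$-bounded datum.
\end{definition}

Note that $D(\varphi,\varphi)=\frac12\sum\Lambda(a,a')(\varphi(a)-\varphi(a'))^2$.
So the kernel of $D$ is $\F_N$, where $N$ is the equivalence relation generated by the support of $\Lambda$.

Choose linear maps $\ell,d$ into Euclidean spaces with $\Lambda=\langle\ell\,\cdot,\ell\,\cdot\rangle$ and $D=\langle d\,\cdot,d\,\cdot\rangle$.
If $\omega$ is $\rho$-bounded, then $D'(\varphi,\psi)=\langle d\varphi,Ad\psi\rangle$ on $\F_\alpha\times\F_\beta$, for an operator $A$ of norm at most $\rho$.
Let $F=\varphi^f$ and $G=\psi^f$.
For $I\subseteq[n]$, let $F^I$ be obtained by applying $d$ in the coordinates of $I$ and $\ell$ in the others.
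Expanding $(\Lambda+D)^{\otimes n}$ and $(\Lambda+D')^{\otimes n}$, we find that at $f\omega$
\begin{equation}\label{eq:expand}
\begin{aligned}
D(\varphi,\varphi)&=\sum_{I\neq\emptyset}\|F^I\|^2,\\
b_\rho(\varphi,\psi)&=\sum_{I\neq\emptyset}\Big(\rho\|F^I\|^2+\rho\|G^I\|^2-2\langle F^I,A^{\otimes I}G^I\rangle\Big).
\end{aligned}
\end{equation}
For $\rho\leq1$ every term is nonnegative, so being $\rho$-bounded is a closed and invariant condition.

For a linear functional $\kappa$ on $\R^Z$, we write $\kappa_iF$ for the result of applying $\kappa$ in coordinate $i$.
An \emph{$N$-difference} is a functional $\partial\varphi=\varphi(a')-\varphi(a)$ with $(a,a')\in N$.
For a subspace $V\subseteq\R^Z$, put
\[V_N^{(n)}=\sum_{i=1}^n\F_N^{\otimes(i-1)}\otimes V\otimes\F_N^{\otimes(n-i)} .\]

\begin{lemma}\label{lem:extremal}
Suppose that some $\rho_0$-bounded datum, with $\rho_0<1$, does not decay.
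Let $\Omega$ be a minimal nonempty closed invariant subset of the closure of its orbit.
Let $\omega$ be a relative interior point of the convex set $\Omega$, and let $\rho$ be least such that $\omega$ is $\rho$-bounded.
At $\omega$, let $\K$ be the kernel of $b_\rho$, let $\F_N$ be the kernel of $D$, and let $\Phi=\F_N+\{\varphi:(\varphi,\psi)\in\K\text{ for some }\psi\}$.
Then $\mu$ has full support, $N$ is a congruence, $\Phi\neq\F_N$, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item Let $\kappa,\kappa'$ be functionals that vanish on $\F_N$ and satisfy $\kappa\varphi=\kappa'\psi$ for all $(\varphi,\psi)\in\K$. Then $\kappa_i\varphi^f=\kappa'_i\psi^f$ for all $(\varphi,\psi)\in\K$ and all $f$ and $i$.
\item $\varphi^f\in\Phi_N^{(n)}\otimes M$ for all $\varphi\in\Phi$ and all $f$.
\item For every endomorphism $s$, some $\varphi^s$ with $\varphi\in\Phi$ is not constant on some $N$-class.
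\end{enumerate}
\end{lemma}
\begin{proof}
The set $\Omega$ is the orbit closure of each of its points.
So it is convex, all its points are $\rho$-bounded, and $0<\rho<1$.
Minimality of $\rho$ gives $\Phi\neq\F_N$.

A nonnegative affine function on $\Omega$ that vanishes at $\omega$ vanishes everywhere.
Since $\B$ is reduced, it follows that $\mu$ has full support.
It also follows that at every $f\omega$, the form $D$ vanishes on $\F_N$ and $b_\rho$ vanishes on $\K$.
By \eqref{eq:expand}, the first fact says that $N$ is a congruence.

Let $(\varphi,\psi)\in\K$.
Every term of $b_\rho$ in \eqref{eq:expand} is zero.
As $\|A^{\otimes I}\|\leq\rho^2<\rho$ for $|I|\geq2$, we get $F^I=G^I=0$ for these $I$.
Summing over all $I$ that contain $i\neq j$ shows that $\partial_i\partial'_jF=\partial_i\partial'_jG=0$ for all $N$-differences $\partial,\partial'$.

The term $I=\{i\}$ says the following.
If we apply $\ell$ to $(F,G)$ in all coordinates other than $i$, and then any linear functional on those coordinates and on $L^2(M)$, the resulting pair lies in $\K$.
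So $\ell^{\otimes(n-1)}$ annihilates $\kappa_iF-\kappa'_iG$.
This element lies in $\F_N^{\otimes(n-1)}\otimes M$, and $\ell$ is isometric on $\F_N$.
This proves (a).
Taking $\kappa'=0$ shows that $F\in\Phi^{\otimes n}\otimes M$.
Together with the vanishing of the second differences, this gives (b).

If (c) fails for $s$, then $D$ vanishes on $\Phi$ at $s\omega$.
By (b) and \eqref{eq:expand}, it then vanishes on $\Phi$ on the orbit closure of $s\omega$, which is $\Omega$.
This contradicts $\Phi\neq\F_N$.
\end{proof}

We apply this to two kinds of data.
In the first, the two functions that are compared commute.

\begin{lemma}\label{lem:commuting}
Let $\mu$ have full support, let $\alpha,\beta$ be congruences on $Z$, and let $\gamma=\alpha\vee\beta$.
Then the datum $(\mu,\Lambda_\gamma,\mu)$ decays.
\end{lemma}
\begin{proof}
Since $\F_\alpha\cap\F_\beta=\F_\gamma$, the datum is $\rho_0$-bounded for some $\rho_0<1$.
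Suppose that it does not decay, and apply Lemma~\ref{lem:extremal}.
At $\omega$ we still have $D'=D$ and $N\leq\gamma$.
As $\rho<1$, we have $d\F_\alpha\cap d\F_\beta=0$.
For $(\varphi,\psi)\in\K$, we have $d\varphi=0$ if and only if $d\psi=0$.
Multiplication by the indicator function of a $\gamma$-class preserves $\F_\alpha$, $\F_\beta$, $\F_N$ and $\K$.

Let $\partial$ be an $N$-difference inside a $\gamma$-class $c$.
By the facts just listed, there are functionals $\kappa,\eta$, supported in $c$ and vanishing on $\F_N$, with the following properties.
The functional $\kappa$ agrees with $\partial$ on $\F_\alpha$ and vanishes on $\F_\beta$.
The functional $\eta$ vanishes on $\F_\alpha$, and $\eta\psi=\partial\varphi$ for all $(\varphi,\psi)\in\K$.
For $(\varphi,\psi)\in\K$, $F=\varphi^f$ and $G=\psi^f$, Lemma~\ref{lem:extremal}(a) gives
\[\kappa_iF=\partial_iF=\eta_iG,\qquad\kappa_iG=\eta_iF=0 .\]
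In particular, $\partial_iF$ depends on the other coordinates only through their $\alpha$-classes, and also only through their $\beta$-classes.
So it depends only on their $\gamma$-classes.
By symmetry, the same is true of $\partial_iG$.

Fix the $\gamma$-classes of all coordinates, and let $i\neq j$.
Since $F(u)$ and $G(u)$ commute for all $u$, taking a second difference gives
\[[\partial_iF,\partial'_jG]+[\partial'_jF,\partial_iG]=0\]
for all $N$-differences $\partial,\partial'$ in the $i$th and $j$th class.
By bilinearity, we may replace $\partial$ by $\kappa$, and $\partial'$ by its functional $\eta'$.
The result is $[\partial_iF,\partial'_jF]=0$.
With Lemma~\ref{lem:extremal}(b) and (c), Lemma~\ref{lem:additive} now shows that $\B$ is hard, a contradiction.
\end{proof}

In the second kind, $\alpha$ and $\beta$ are the equality relation and $\Gamma=\frac12(\mu+\Lambda)$.
We call this a \emph{noise datum}.
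It is $\frac12$-bounded.

\begin{definition}
A \emph{linear layer} on a quotient $Q$ consists of a congruence $N$ on $Q$ and a nonzero subspace $V\subseteq\R^Q$ with the following properties.
We have $\F_NV\subseteq V$, and $\varphi^f\in V_N^{(n)}\otimes M$ for all $\varphi\in V$ and all $f$.
Moreover, $V\perp\F_N$ for some distribution of full support.
\end{definition}

\begin{lemma}\label{lem:layer}
If a noise datum on $Q$ does not decay, then $Q$ has a linear layer.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:extremal}.
Let $c$ be largest such that $\mu-cD$ is positive semidefinite on $\Phi$ at $\omega$, and let $V\neq0$ be the kernel of this form on $\Phi$.
Since $D$ vanishes on $\F_N$, we have $V\perp\F_N$.

For $\varphi\in\Phi$, write $\varphi^f=F_0+\sum_iF_i$.
Here $F_0\in\F_N^{\otimes n}\otimes M$, and $F_i$ lies in $\Phi\ominus\F_N$ in coordinate $i$ and in $\F_N$ in the others.
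At $f\omega$, the value of $\mu-cD$ on $\varphi$ is
\[\|F_0\|^2+\sum_i\big(\|F_i\|^2-c\,\|d_iF_i\|^2\big),\]
and every term is nonnegative.
So $\mu-cD$ is positive semidefinite on $\Phi$ throughout $\Omega$, and hence vanishes on $V$ throughout $\Omega$.
For $\varphi\in V$, this means that $F_0=0$ and that $F_i$ lies in $V$ in coordinate $i$.
The span of $\F_NV$ is now a linear layer.
\end{proof}

The next lemma is the heart of the argument.
The increments in a linear layer need not commute a priori; they could, for instance, anticommute.
We rule this out by conjugating a polymorphism at a single point.

\begin{lemma}\label{lem:nolayer}
No quotient has a linear layer. Consequently, every noise datum decays.
\end{lemma}
\begin{proof}
Let $(N,V)$ be a linear layer on $Q$, with $|Q|$ minimal, and let $\mu$ have full support with $V\perp\F_N$.
Let $\theta$ be any congruence on a set $B_z$ in the domain of $Q$.
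Since $\varphi^f\in V_N^{(n)}\otimes M$ for $\varphi\in V$, the condition $V\perp\F_\theta$ on a distribution is closed and invariant.
So if it holds at some point of the orbit closure of $\mu$, we may replace $\mu$ by a distribution of full support that satisfies it, without losing any earlier condition of this kind.

\emph{Step 1. We may assume that $V\perp\F_\gamma$ for every congruence $\gamma$ on $Q$ other than equality.}
Consider the noise datum on $Q/\gamma$ given by the image of $\Lambda_N$.
It decays, by Lemma~\ref{lem:layer} and the minimality of $|Q|$.
After applying $f$, its form $D'$ takes on $\psi\in\F_\gamma$ the value
\begin{equation}\label{eq:levels}
\sum_{k\geq1}2^{-k}\,\|(\psi^f)^{=k}\|^2,
\end{equation}
where $(\cdot)^{=k}$ is the component in the $k$th level relative to $N$.
So along some sequence of polymorphisms, $(\psi^f)^{=1}\to0$ for all $\psi\in\F_\gamma$.
For $\varphi\in V$, the function $\varphi^f$ lies in the first level, and so $\langle\varphi^f,\psi^f\rangle\to0$.
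Thus $V\perp\F_\gamma$ at a limit point of the orbit.

\emph{Step 2. We may assume that $V\perp\F_\beta$ whenever $\beta$ is the kernel of a boundary arrow $\pi\colon B_z\to B_y$.}
Let $\alpha=\ker q_z$ and $\gamma=\alpha\vee\beta$.
Since $\gamma>\alpha$, Step 1 gives $\Pi_\gamma^{\otimes n}\varphi^f=0$ for $\varphi\in V$.
By Lemma~\ref{lem:commuting}, there is a sequence of polymorphisms along which
\[\langle\varphi^f,\psi^f\rangle-\langle\Pi_\gamma^{\otimes n}\varphi^f,\psi^f\rangle\to0\]
for all $\varphi\in\F_\alpha$ and $\psi\in\F_\beta$.
So $V\perp\F_\beta$ at a limit point.

\emph{Step 3. The increments commute.}
Let $\varphi\in V$, and write $F=\varphi^f=\sum_iF_i$, with $F_i$ in $V$ in coordinate $i$ and in $\F_N$ in the others.
Fix $w\in Q^n$ and an index $i$.
Let $\pi\colon B_z\to B_y$ be a boundary arrow, and let $u\in B_z^n$ satisfy $q_zu=w$.

Replace $u_i$ by a $\mu$-random element that has the same image under $\pi$ and whose image in $Q$ lies in the same $N$-class.
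The resulting values of $F$ all commute with $f(\pi u)$.
By Step 2 and $\F_NV\subseteq V$, their average is $F(w)-F_i(w)$.
Hence $F_i(w)$ commutes with $f(\pi u)$.

Define $f'$ by conjugating $f(u)$ with $e^{\sqrt{-1}\,tF_i(w)}$, for all $z$ in the domain of $Q$ and all $u\in B_z^n$ with $q_zu=w$.
Leave all other PVMs unchanged.
By the previous paragraph, $f'$ is a polymorphism.
So $\varphi^{f'}-\varphi^f$ lies in $V_N^{(n)}\otimes M$, and it is supported at $w$.
Suppose that $w_i$ and $w_j$, for some $j\neq i$, lie in $N$-classes with more than one element.
Taking a second difference shows that $\varphi^{f'}(w)=\varphi^f(w)$ for all real $t$, and so $[F_i(w),F(w)]=0$.
Take an $N$-difference of this identity in coordinate $j$, and then one in coordinate $i$.
We get $[\partial_iF,\partial'_jF]=0$.

Thus condition (i) of Lemma~\ref{lem:additive} holds for $V$.
Suppose that (ii) fails for $s$.
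Then $\varphi^s=0$ for all $\varphi\in V$, because $V\cap\F_N=0$.
So $s\mu$ is supported on the common zero set of $V$, which is preserved by all polymorphisms.
This is impossible, since $s\mu$ generates $\B$.
Hence $\B$ is hard, a contradiction.
\end{proof}

For $F\in L^2(\mu_x^{\otimes n})\otimes L^2(M)$, write $F_\theta=\Pi_\theta^{\otimes n}F$.

\begin{proposition}\label{prop:mixing}
Let $\mu$ have full support.
There is a sequence of polymorphisms $f_j$ with the following property.
Let $\theta$ be a congruence on some $B_x$, and let $S$ be a contraction from $L^2(\mu_x)$ to a Hilbert space that is isometric exactly on $\F_\theta$.
Then for all $\varphi\in\R^{B_x}$, the functions $F=\varphi^{f_j}$ satisfy $\|S^{\otimes n}(F-F_\theta)\|\to0$.
In particular, $\|(F_\theta)_\eta-F_{\theta\vee\eta}\|\to0$ for all congruences $\theta,\eta$.
\end{proposition}
\begin{proof}
Let the polymorphisms act simultaneously on the noise data given by all the couplings $\Lambda_\theta$.
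By Lemma~\ref{lem:nolayer}, we can pass to a point of the orbit closure at which the first datum is $0$-bounded, then to one at which the second is as well, and so on.
By \eqref{eq:levels}, this gives a sequence along which $\|F^{=k}\|\to0$ for each $k\geq1$, relative to every $\theta$.
The operator $(S^*S)^{\otimes n}$ preserves the levels, and has norm at most $\rho^k$ on the $k$th level, for some $\rho<1$.
This proves the first claim.
For the second, apply it to $S=\Pi_\eta\Pi_\theta$ and the congruence $\theta\vee\eta$.
\end{proof}

\section{From distributions to sections}\label{sec:sections}

A POVM solution $E$ is \emph{sharp modulo} a congruence $\theta$ on $B_x$ if $E_x$ induces a PVM on $B_x/\theta$.
Equivalently, the coupling $\lambda_x(a,a')=\tau(E_x(a)E_x(a'))$ is supported in $\theta$.
Polymorphisms act on POVM solutions by
\[(fE)(a)=\sum_uE(u_1)\otimes\dots\otimes E(u_n)\otimes f(u)_a .\]
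This action is compatible with the actions on the distribution $\tau E$ and on $\lambda$.
Sharpness modulo a congruence is preserved by polymorphisms and by ultraproducts.

\begin{lemma}\label{lem:sharpen}
Let $Q$ be a quotient of a reduced diagram.
Let $E$ be a POVM solution such that $E_z(\varphi\psi)=E_z(\varphi)E_z(\psi)$ for every boundary arrow $\pi\colon B_z\to B_y$, all $\varphi\in\F_{\ker q_z}$ and all $\psi\in\F_{\ker\pi}$.
Then there is a POVM solution with the same support that induces a PVM on $Q$, and that is sharp modulo every congruence modulo which $E$ is sharp.
\end{lemma}
\begin{proof}
Let $(A_j)$ be the POVM that $E$ induces on $Q=\{1,\dots,r\}$.
Let $\mathcal A$ be the von Neumann algebra it generates, and let $e_j$ be the support of $A_j$.
Put
\[p_j=(e_1\vee\dots\vee e_j)-(e_1\vee\dots\vee e_{j-1}).\]
Then $\sum_jp_j=1$.
By Kaplansky's formula, there are partial isometries $v_j\in\mathcal A$ with $v_j^*v_j=p_j$ and $v_jv_j^*\leq e_j$, and we take $v_1=e_1$.

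Let $z$ be in the domain of $Q$, and let $q_z(a)=j$.
Since $0\leq E_z(a)\leq A_j$, there is a unique $T_z(a)\in e_jMe_j$ with $E_z(a)=A_j^{1/2}T_z(a)A_j^{1/2}$, and it is positive.
Put $E'_z(a)=v_j^*T_z(a)v_j$, and let $E'=E$ outside the domain.
By uniqueness, $E'$ is compatible with the arrows inside the domain, and it induces the PVM $(p_j)$ on $Q$.

Suppose that a set $c\subseteq B_z$ satisfies $E_z(c\cap q_z^{-1}(j))=A_jE_z(c)$ for all $j$.
Then $E_z(c)$ commutes with $\mathcal A$, and so $E'_z(c)=\sum_jv_j^*e_jE_z(c)v_j=E_z(c)$.
This applies to the fibres of boundary arrows, so $E'$ is a POVM solution.
It also applies whenever $E_z(c)$ is a projection, so sharpness is preserved.

Finally, the support of $E'$ is contained in that of $E$, and the two agree outside the domain and over the first element of $Q$.
Take the direct sum over all orderings of $Q$.
\end{proof}

\begin{proposition}\label{prop:section}
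A diagram that is not hard and has a flat distribution has a section.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:flat} and induction on $\sum_x|B_x|$, we may assume that the diagram is reduced.
Among the POVM solutions of full support, choose $E$ so that the set of congruences modulo which it is sharp is maximal.
Replacing $E$ by a suitable $fE$, we may assume that the supports of the couplings $\lambda_x$ are as large as possible, and hence invariant.
Each of them then generates a congruence $N_x$, which is the least one modulo which $E_x$ is sharp.
By maximality, and since the diagram is reduced, we have:
\begin{itemize}
\item[$(*)$] if a POVM solution with flat support is sharp modulo all $N_y$, and modulo a congruence $\theta$ on $B_x$, then $N_x\leq\theta$.
\end{itemize}

Suppose that $E$ is not a section.
Let $Q$ be a quotient of minimum size on which $E$ does not induce a PVM.
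Let $(f_j)$ be given by Proposition~\ref{prop:mixing} for $\mu=\tau E$, and let $E'$ be an ultraproduct of the $f_jE$.
It has flat support and is sharp modulo all $N_y$.
We show that $E'$ satisfies the hypothesis of Lemma~\ref{lem:sharpen}, which contradicts $(*)$.

Fix a boundary arrow $\pi\colon B_z\to B_y$.
Put $N=N_z$ and $\alpha=\ker q_z$, and let $\beta=\ker\pi\vee(\alpha\wedge N)$.
We have $N\not\leq\alpha$, and by the choice of $Q$, every congruence strictly above $\alpha$ contains $N$.
Write $\approx$ for equality up to an error that tends to $0$ in norm as $j\to\infty$.

The map $\chi\mapsto E_z(\chi)$ is a contraction from $L^2(\mu_z)$ to $L^2(M)$ that is isometric exactly on $\F_N$, and it is multiplicative on $\F_N$.
By Proposition~\ref{prop:mixing},
\begin{equation}\label{eq:pure}
(f_jE)(\chi)\approx E_z^{\otimes n}\big((\chi^{f_j})_N\big)\qquad(\chi\in\R^{B_z}).
\end{equation}

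\emph{Case 1: $\beta\wedge N\not\leq\alpha$.}
Then $\eta=\alpha\vee(\beta\wedge N)$ contains $N$, so $\eta=\alpha\vee N$.
Let $F=\varphi^{f_j}$ and $G=\psi^{f_j}$, where $\varphi\in\F_\alpha$ and $\psi\in\F_{\ker\pi}$.
Proposition~\ref{prop:mixing} gives $G_{\alpha\wedge N}\approx G_\beta$ and $F_{\beta\wedge N}\approx F_\eta\approx F_N$.
All these functions are uniformly bounded in operator norm, so
\begin{align*}
(FG)_N&=(FG_{\alpha\wedge N})_N\approx(FG_\beta)_N=(F_{\beta\wedge N}G_\beta)_N\\
&\approx F_N(G_\beta)_N\approx F_N(G_{\alpha\wedge N})_N=F_NG_N .
\end{align*}
By \eqref{eq:pure}, $E'_z(\varphi\psi)=E'_z(\varphi)E'_z(\psi)$, as required.

\emph{Case 2: $\beta\wedge N\leq\alpha$.}
We show that this case cannot occur.
Here $\alpha\wedge N=\beta\wedge N$, and $\gamma=\alpha\vee\beta$ contains $N$ because $\beta\not\leq\alpha$.
On $Z=B_z/(\alpha\wedge N)$, consider the relation
\[R=N\cap(\alpha\circ\beta)\cap(\beta\circ\alpha),\]
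which is reflexive and symmetric.
We check the hypotheses of Lemma~\ref{lem:abelian}.

Let $u,v\in Z^n$ be coordinatewise in $R$, and choose $w$ with $u\mathrel\alpha w\mathrel\beta v$.
The PVM $f(u)$ is generated by its images on $Z/\alpha$ and $Z/N$, and $f(v)$ by its images on $Z/\beta$ and $Z/N$.
The two images on $Z/N$ coincide, and the other two are images of $f(w)$.
Hence $f(u)$ and $f(v)$ commute.
Together with the same argument for $\beta\circ\alpha$, this also shows that $R$ is invariant.

If $u$ and $v$ are coordinatewise in $N$, then $\Delta_f(u,v)$ is unchanged when computed on $Z/\alpha$ or on $Z/\beta$, since both $\alpha\wedge N$ and $\beta\wedge N$ are trivial on $Z$.
So a common entry of $u$ and $v$ can be moved within its $\alpha$-class or its $\beta$-class without changing $\Delta_f(u,v)$.
It can therefore be moved within its $\gamma$-class.
As $N\leq\gamma$, condition (ii) follows.

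For (iii), let $\varphi,\psi$ be the indicator functions of an $\alpha$-class and a $\beta$-class that are disjoint, and let $F=\varphi^{f_j}$ and $G=\psi^{f_j}$.
By \eqref{eq:pure} and Proposition~\ref{prop:mixing},
\[(f_j\lambda_z)(\varphi,\psi)\approx\langle F_N,G_N\rangle\approx\langle F_{\alpha\vee N},G_{\beta\vee N}\rangle\approx\langle F_\gamma,G_\gamma\rangle\approx\langle F,G\rangle=0 .\]
So the coupling $\lambda'_z$ of $E'$, viewed on $Z$, is supported in $R$.
If an endomorphism $s$ had $s(a)=s(a')$ for all $(a,a')\in R$, then $sE'$ would be sharp modulo $\alpha\wedge N$, contrary to $(*)$.
Thus the diagram is hard, a contradiction.
\end{proof}

\section{Quantum homomorphisms to smooth digraphs}\label{sec:main}

Let $A$ be tame.
A flat distribution on $\D(X)$ generates, under the quantum polymorphisms of $A$, an $A$-closed subdiagram.
This subdiagram is the support of a flat distribution by Lemma~\ref{lem:flat}, and it is not hard by Lemma~\ref{lem:hard}.
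By Proposition~\ref{prop:section} it has a section, and so $X\toqc A$.

Conversely, if $P$ is a section and $\xi\in L^2(M)$ is a unit vector, then $\mu_x(a)=\|P_x(a)\xi\|^2$ is a flat distribution.
Indeed, $P_x(\varphi)\xi$ depends only on the $\sim$-class of $(x,\varphi)$ on the support of $\mu$.

\begin{lemma}\label{lem:fold}
Let $A$ be tame, and let $X\toqc A$ with $|X|>|A|$.
Then two distinct elements of $X$ can be identified so that the resulting structure $X'$ satisfies $X'\toqc A$.
\end{lemma}
\begin{proof}
Let $\B$ be minimal among the $A$-closed subdiagrams of $\D(X)$ that are supports of flat distributions, and let $P$ be a section of $\B$.
By taking a direct sum, choose a quantum endomorphism $s$ of $A$ such that, at every node, $s(a)_b\neq0$ whenever this holds for some quantum endomorphism of $A$.

Suppose that $P_z(a)\neq0$.
A unit vector in the range of $P_z(a)$ gives a flat distribution that is concentrated on $a$ at the node $z$.
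By minimality it generates $\B$, so $B_z=\{b:s(a)_b\neq0\}$.
Replacing $P$ by $sP$, we may assume that $P$ has full support, and then this holds for every $a\in B_z$.
Therefore $s$ defines a Markov chain on each $B_z$ with positive transition probabilities.
The stationary laws of these chains form a distribution $\nu$ of full support on $\B$.

Since $|X|>|A|$, counting traces gives distinct $x,x'\in X$ and $a\in A$ with $P_x(a)P_{x'}(a)\neq0$.
Then $B_x=B_{x'}$ and $\nu_x=\nu_{x'}$.
Let $X'$ be obtained by identifying $x$ and $x'$.
Then $\nu$ defines a distribution on $\D(X')$, and it suffices to prove that this distribution is flat.

Consider a closed walk $y_0,\dots,y_k=y_0$ in its support.
Let $Q$ be obtained from the disjoint union of $B_{y_0},\dots,B_{y_k}$ by gluing along the arrows of the walk, and let $q_i\colon B_{y_i}\to Q$ be the natural maps.
Any functions that match along the walk factor through $Q$, so we must show that $q_0=q_k$.

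The PVM $(q_i)_*s(b)$ depends only on $q_i(b)$, and not on $i$.
Suppose that $y_i=y_j$, and that $q_i(b)=q_j(b)$ for one element $b$.
Then $(q_i)_*s(b)=(q_j)_*s(b)$, and all entries of $s(b)$ on $B_{y_i}$ are nonzero, so $q_i=q_j$.
It is therefore enough to find one point of agreement.

If the walk avoids the merged node, then $q_0=q_k$ because $\B$ is flat.
Otherwise, cut it at its visits to the merged node.
Each piece lifts to $\B$, and so the PVM $(q_i)_*P_{y_i}$ is constant along it.
A piece from a visit $i$ to the next visit $j$ gives $(q_i)_*P_v=(q_j)_*P_{v'}$ with $v,v'\in\{x,x'\}$.
Since $P_v(a)P_{v'}(a)\neq0$, we get $q_i(a)=q_j(a)$.
So the same map $q$ appears at all visits, and we are done if $y_0$ is the merged node.
If it is not, the first and last pieces give
\[(q_0)_*P_{y_0}=q_*P_v,\qquad(q_k)_*P_{y_0}=q_*P_{v'}\]
with $v,v'\in\{x,x'\}$.
The entries of these two PVMs at $q(a)$ are not orthogonal.
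Hence $q_0(b)=q(a)=q_k(b)$ for some $b$, and so $q_0=q_k$.
\end{proof}

\begin{proposition}\label{prop:classical}
If $A$ is tame, then there is a structure $C$ of bounded width with $A\to C$ and $C\toqc A$.
\end{proposition}
\begin{proof}
Let $C$ be the disjoint union of all structures $Y$, up to isomorphism, with $|Y|\leq|A|$ and $Y\toqc A$.
Then $A\to C$ and $C\toqc A$.
By Lemma~\ref{lem:fold}, $X\toqc A$ implies $X\to C$.

Suppose that $C$ does not have bounded width.
By Theorem~\ref{thm:known}(b), its classical polymorphisms have a minor-preserving map to some $\Aff_p$.
Classical solvability of linear systems is decidable, so by Lemma~\ref{lem:linear} some system $\mathcal S$ over $\Z_p$ has a finite-dimensional operator solution but no classical solution.
Then $X_{\mathcal S}(C)\toq C\toqc A$, and therefore $X_{\mathcal S}(C)\to C$.
Applying the minor-preserving map and \eqref{eq:bary} gives a classical solution of $\mathcal S$, a contradiction.
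\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) We may assume that $H$ is a disjoint union of directed cycles, and that $X$ is connected.
Let $P$ be a quantum homomorphism from $X$ to $H$, and write $a^+$ for the successor of $a$ in $H$.
For every arc $(x,y)$ of $X$, we have $P_x(a)=P_y(a^+)$.
Fix $x_0$ and $a_0$ with $P_{x_0}(a_0)\neq0$.
Every $x$ then has a unique vertex $h(x)$ with $P_x(h(x))=P_{x_0}(a_0)$, and $h$ is a homomorphism.
Its existence can be tested by trying all values of $a_0$ and propagating.

(ii) Suppose that $H$ is tame.
Let $C$ be given by Proposition~\ref{prop:classical}.
By Theorem~\ref{thm:known}(b), after passing to its core we may assume that $C$ has a weak near-unanimity polymorphism.
Let $C_0$ be the subgraph induced by the vertices that lie on a two-way infinite directed walk.
It is smooth and is preserved by all polymorphisms of $C$.
Since $H$ is smooth, $H\to C_0$.
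By Theorem~\ref{thm:known}(a), $C_0$ retracts onto a disjoint union $Z$ of directed cycles.
So $H\to Z$ and $Z\toqc H$.

Let $P$ be a quantum homomorphism from $Z$ to $H$, and let $z_0,\dots,z_{r-1}$ be one of the cycles of $Z$.
Choose $a_0$ with $P_{z_0}(a_0)\neq0$.
We have
\[P_{z_0}(a_0)=\sum_{a_1,\dots,a_{r-1}}P_{z_0}(a_0)P_{z_1}(a_1)\cdots P_{z_{r-1}}(a_{r-1})P_{z_0}(a_0),\]
so some term on the right is nonzero.
Its indices form a closed directed walk of length $r$ in $H$.
Thus $Z\to H$, and $H$ is homomorphically equivalent to $Z$.
\end{proof}

\begin{remark}
Two questions are not answered here.
First, the proof uses the commutation of measurements on adjacent vertices, so it does not cover the non-oracular model of~\cite{MR}.
Second, Proposition~\ref{prop:classical} gives $C\toqc A$ and not $C\toq A$, so it does not yield a finite-dimensional dichotomy for arbitrary structures.
For smooth digraphs this difference is harmless, because only directed cycles have to be mapped back to $H$.
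\end{remark}

\end{document}
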